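# The moduli space of stable curves of genus g ≥ 4 is not a Mori dream space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Cox ring of $\overline M_g$ is not finitely generated for any $g\ge4$, in any characteristic. Over $\mathbb C$ the bound is sharp. We also show that $\overline M_{0,n}/S_n$ and the Kontsevich spaces $\overline M_{0,0}(\mathbb P^r,d)$, $r\geq 3$, are not Mori dream spaces for large $n$ and $d$.

## 1. Introduction

A normal $\mathbb Q$-factorial projective variety with $\mathrm{Pic}_{\mathbb Q}=N^1_{\mathbb Q}$ is a *Mori dream space* (MDS) if and only if its Cox ring is finitely generated [HK].

### Previous results

With marked points, much is known. In characteristic zero, $\overline M_{g,n}$ is not a MDS in the following cases.

- $g\ge3$, $n\ge1$: Keel [Ke]. See also Choi [Ch].
- $g=2$, $n\ge2$: Mullane [Mu1].
- $g=1$, $n\ge3$: Chen–Coskun [CC1].
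- $g=0$, $n\ge134$: Castravet–Tevelev [CT]. The bound was lowered to $13$ [GK], to $10$ [HKL], to $8$ [Mu2], and recently to the optimal value $7$ by Braun [Br].

The MDS property passes to images [Ok], but its failure does not. So these results say nothing about the spaces without labelled points.

To my knowledge, no $g$ was known for which $\overline M_g$ fails to be a MDS. The quotient $\overline M_{0,n}/S_n$ is a MDS for $n\le7$ and was expected to be one for all $n$ [Mo]. That problem is recorded as open in [Fe] and [BM, Remark 7.8]. Chen and Coskun asked whether $\overline M_{0,0}(\mathbb P^d,d)$ is a MDS [CC2, Question 3.21]. The answer is known to be yes for $d\le4$, the last case being due to Massarenti [Ma].

### New results

Let $\lambda,\delta_0,\delta_1,\dots$ be the Hodge and boundary classes on the stack $\overline{\mathcal M}_g$.

**Theorem A.** *Let $g\ge4$, and let $k$ be an algebraically closed field of any characteristic. The ring*
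$$R=\bigoplus_{a,m\ge0}R_{a,m},\qquad R_{a,m}=H^0(\overline{\mathcal M}_g,\ a\lambda-m\delta_2),$$
*is not finitely generated. Hence $\overline M_g$ is not a Mori dream space.*

*If $k=\mathbb C$, then for every sufficiently large rational number $a$, the section ring of the big divisor $a\lambda-\delta_2$ is not finitely generated.*

**Theorem B.** *Over $\mathbb C$, $\overline M_3$ is a Mori dream space. Thus $\overline M_g$ is a Mori dream space if and only if $g\le3$.*

The case of $\overline M_2=\overline M_{0,6}/S_6$ is well known. The proof in genus three is assembled from known geometry of $\overline M_3$ ([Fa], [HL]; see also [Ru]). It is included to show that Theorem A is sharp.

**Theorem C.** *Work over $\mathbb C$, and suppose that $\overline M_{0,m}$ is not a MDS. Then:*

1. *$\overline M_{0,n}/S_n$ is not a MDS for $n\ge2^m+3$;*
2. *$\overline M_{0,0}(\mathbb P^r,d)$ is not a MDS for $r\ge3$ and $d\ge2^m-1$.*

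By [CT], both genus zero questions therefore have negative answers. With $m=10$ [HKL], the bounds are $n\ge1027$ and $d\ge1023$. With $m=7$ [Br], they are $n\ge131$ and $d\ge127$. In particular, the space $\overline H_g\cong\overline M_{0,2g+2}/S_{2g+2}$ of stable hyperelliptic curves is then not a MDS for $g\ge65$.

### Method

Our argument resembles that of [CT], which transports finite generation from a moduli space to a well-chosen surface, where it becomes a false statement about a Rees algebra. Castravet and Tevelev reach their surface as an *image* of the moduli space. We reach ours inside a *fibre* of a contraction.

For Theorem A, the contraction is the Torelli map $\tau$, the Rees algebra is $\bigoplus_m\tau_*\mathcal O(-m\delta_2)$, and the surface is $C\times C$, parametrising a curve $C$ with two elliptic tails. Étale locally on the target, $\delta_1$ splits into two divisors. This supplies the extra divisor class needed to reach genus four. For Theorem C, the fibre is $\overline M_{0,m}$ itself.

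The surface $C\times C$ also underlies Keel's example [Ke], although his obstruction is different and disappears in positive characteristic. Our obstruction is a Newton polygon with infinitely many slopes along a codimension two stratum. This is in the spirit of Nakayama's counterexample to Zariski decomposition [Na].

## 2. Localising finite generation

For line bundles $L_1,\dots,L_r$ on $X$, put
$$R(X;L_1,\dots,L_r)=\bigoplus_{m\in\mathbb N^r}H^0\Big(X,\sum m_iL_i\Big).$$
We use three standard facts for normal projective $X$ (see [HK, §2] and [Ok]).

- Finite generation is unaffected by replacing the $L_i$ with positive multiples.
- The ring is finitely generated if all the $L_i$ are semiample.
- The ring is finitely generated for all choices of the $L_i$ if $X$ is a MDS.

Let $f:X\to Y$ be a morphism of projective schemes over $k$. Let $A=f^*\mathcal O_Y(1)$ with $\mathcal O_Y(1)$ very ample, and let $y\in Y$ be a closed point.

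A *neighbourhood* of $y$ will mean an étale map $U\to Y$, with $U$ affine, having exactly one point over $y$, together with a trivialisation of $\mathcal O_Y(1)$ on $U$. Write $X_U=X\times_YU$. Since $f$ is proper, a closed subset of $X_U$ that misses the fibre over $y$ can be removed by shrinking $U$.

**Lemma 2.1.** *Let $L$ be a line bundle on $X$. For $a\gg0$, the $\mathcal O(U)$-module $H^0(X_U,L)$ is generated by the image of $H^0(X,L+aA)$.*

*Proof.* The sheaf $(f_*L)(a)$ is globally generated for $a\gg0$, and $f_*$ commutes with flat base change. ∎

**Lemma 2.2.** *Let $Z$ be proper over a neighbourhood of $y$. Any decomposition of the fibre $Z_y$ into open and closed subsets extends to such a decomposition of $Z_U$, for a suitable neighbourhood $U$.*

*Proof.* Stein factorisation reduces this to the case of a finite morphism. A finite algebra over the henselian ring $\mathcal O^h_{Y,y}$ is a product of local rings, and its idempotents are defined over some $U$. ∎

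## 3. Proof of Theorem A

Put
$$\mathcal M=\overline{\mathcal M}_g,\qquad X=\overline M_g,\qquad h=g-2\ge2,\qquad \sigma=2h-1.$$
Every line bundle on $\mathcal M$ has a power that descends to $X$, with the same sections. This also holds after an étale base change of $X$.

We use the usual description of the boundary [ACG, Ch. XI and XIII]. Each node of a stable curve determines a smooth local branch of the boundary, cut out by a smoothing parameter. The conormal bundle of this branch is the tensor product of the two cotangent lines at the node.

### 3.1. A fibre of the Torelli map

Let $\tau:X\to Y$ be the Torelli morphism to the Satake (minimal) compactification of $A_g$; see [FC, Ch. V, §2] for arbitrary characteristic. It sends a stable curve to the polarised Jacobian of its normalisation, and $\tau^*\mathcal O_Y(1)$ is a positive multiple of $\lambda$.

Fix a smooth curve $C$ of genus $h$ and two non-isomorphic elliptic curves $E_1,E_2$. Put
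$$y=[J(C)\times E_1\times E_2],\qquad F=\tau^{-1}(y).$$

A curve in $F$ is of compact type. By unique decomposition of principally polarised abelian varieties and the Torelli theorem, its non-rational components are $C,E_1,E_2$. By stability, either these three curves form a chain, or all three are attached to a single $\mathbb P^1$. So $F$ is covered by the following three families.

- $\varphi_0:C\times C\to\mathcal M$. For a point $(p_1,p_2)$, take the stable model of $(C;p_1,p_2)$ and attach $E_i$ at the $i$-th marking.
- $\varphi_1:E_1\times C\to\mathcal M$. For a point $(e,p)$, take the stable model of $(E_1;0,e)$. Attach $E_2$ at the first marking and $(C,p)$ at the second.
- $\varphi_2:E_2\times C\to\mathcal M$, defined symmetrically.

The normalisation of $\delta_1$ is $\overline{\mathcal M}_{1,1}\times\overline{\mathcal M}_{g-1,1}$, which parametrises curves with a chosen genus one tail. Its fibre over $y$ splits into two open and closed parts, according to whether the tail is $E_1$ or $E_2$. Apply Lemma 2.2 to its coarse space. We obtain a neighbourhood $U$ such that, on the smooth stack $\mathcal M_U$,
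$$\delta_1=B_1+B_2$$
with $B_1,B_2$ effective Cartier divisors. At a curve of $F$ having $E_i$ as a tail, $B_i$ is the branch belonging to the node that cuts off $E_i$. The divisor $B_i$ does not pass through the other points of $F$.

The maps $\varphi_i$ lift to $\mathcal M_U$, and we now compute pullbacks. On $C\times C$, let $\Delta$ be the diagonal and $K_i=\mathrm{pr}_i^*K_C$. The cotangent line at the $i$-th marking is $K_i+\Delta$. Along $\Delta$, a node cutting off $C$ appears, with multiplicity one. Hence
$$\varphi_0^*B_i=-K_i-\Delta,\qquad\varphi_0^*\delta_2=\Delta,\qquad\varphi_0^*\lambda=0.\tag{1}$$

On $E_i\times C$, write $[0]$ and $K_C$ for the pullbacks from the two factors. Both cotangent lines of the family $(E_i;0,e)$ equal $[0]$. Along $e=0$, a node cutting off $E_i$ appears, with multiplicity one. Hence, for $\{i,j\}=\{1,2\}$,
$$\varphi_i^*B_i=[0],\qquad\varphi_i^*B_j=-[0],\qquad\varphi_i^*\delta_2=-[0]-K_C.\tag{2}$$

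### 3.2. A family of valuations

Fix a point $z=\varphi_0(p_1,p_2)$ with $p_1\ne p_2$. Its universal deformation ring is $k[[t_1,t_2,u_1,\dots,u_{3g-5}]]$, where $t_i$ is a local equation of $B_i$. For real $w>0$, define a valuation on this ring by
$$v_w\Big(\sum f_{ij}(u)\,t_1^it_2^j\Big)=\min\{wi+j: f_{ij}\ne0\}.$$
It vanishes on units. So it is defined on sections of line bundles on $\mathcal M$ or $\mathcal M_U$.

The next two propositions show that $\sigma$ is a threshold which is approached by elements of $R$ but is never attained.

**Proposition 3.1.** *For every $w\in(0,\sigma)$, there exist $a,m$ and $s\in R_{a,m}$ with $v_w(s)<m$.*

*Proof.* Choose a rational number $c$ with $w<c<\sigma$. For an integer $n\ge1$, consider the $\mathbb Q$-divisor
$$L=-B_1-nB_2-(n+c)\delta_2$$
on $\mathcal M_U$. By (1) and (2),
$$\begin{aligned}
\varphi_0^*L&=K_1+(1-c)\Delta+nK_2,\\
\varphi_1^*L&=(2n+c-1)[0]+(n+c)K_C,\\
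\varphi_2^*L&=(1+c)[0]+(n+c)K_C.
\end{aligned}$$
The last two classes are ample. The class $K_1+(1-c)\Delta$ has degree $\sigma-c>0$ on the fibres of $\mathrm{pr}_2$, so it is $\mathrm{pr}_2$-ample. Since $K_C$ is ample, $\varphi_0^*L$ is ample for $n\gg0$. Fix such an $n$.

The three surfaces map finitely to $F$ and cover it, so $L$ is ample on $F$. Ampleness is an open condition on the base of a proper morphism. After shrinking $U$, we may therefore assume that $L$ is ample on $X_U$.

For sufficiently large and divisible $\ell$, there is then a section of $\ell L$ that does not vanish at $z$. Multiply it by the canonical section of $\ell B_1+\ell nB_2$. This gives
$$s'\in H^0(X_U,-m\delta_2),\qquad m=\ell(n+c),$$
whose expansion at $z$ is a unit times $t_1^\ell t_2^{\ell n}$. Thus $v_w(s')=\ell(w+n)<m$.

By Lemma 2.1, we can write $s'=\sum f_\alpha s_\alpha$ with $f_\alpha\in\mathcal O(U)$ and $s_\alpha\in R_{a,m}$ for some $a$. Since $v_w(f_\alpha)\ge0$, some $s_\alpha$ satisfies $v_w(s_\alpha)<m$. ∎

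**Proposition 3.2.** *For every nonzero $s\in R_{a,m}$, there is $\varepsilon>0$ such that $v_w(s)\ge m$ for all irrational $w\in(\sigma-\varepsilon,\sigma)$.*

*Proof.* Let $w>0$ be irrational. Then $v_w(s)=wi+j$ for a unique pair $(i,j)\in\mathbb N^2$. We claim that
$$\sigma i+j>m\qquad\text{or}\qquad(i,j)=(0,m).\tag{3}$$

Let $S$ be the smooth irreducible stack of tuples $(C',q_1,q_2,E_1',E_2')$. Here $C'$ is a smooth curve of genus $h$, the points $q_1,q_2\in C'$ may coincide, and $E_1',E_2'$ are elliptic curves. The construction of $\varphi_0$ gives an unramified map $\iota:S\to\mathcal M$.

Étale locally, $\iota$ is the embedding $\{t_1=t_2=0\}$, where $t_1,t_2$ are the smoothing parameters of the two labelled nodes. Each $t_\nu$ is well defined up to a unit, and it generates the conormal line bundle $N_\nu$ of its branch, restricted to $S$.

Filter these local charts by the ideals
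$$I_\rho=(t_1^\alpha t_2^\beta: w\alpha+\beta\ge\rho).$$
They do not depend on the choice of the $t_\nu$. The weights $w\alpha+\beta$ are distinct and form a discrete set. So the successive quotients of the filtration are the line bundles $N_1^\alpha\otimes N_2^\beta$ on $S$.

Take the largest weight $\rho=w\alpha+\beta$ such that $s$ lies in $I_\rho$ along all of $S$. The class of $s$ is then a nonzero section
$$\bar s\in H^0\big(S,\ \iota^*\mathcal O(a\lambda-m\delta_2)\otimes N_1^\alpha\otimes N_2^\beta\big).$$
Since $S$ is integral, the germ of $\bar s$ at $(C,p_1,p_2,E_1,E_2)$ is nonzero. Therefore $(\alpha,\beta)=(i,j)$.

Choose $C',E_1',E_2'$ so that $\bar s$ is not identically zero on the corresponding surface $C'\times C'$. By the computation (1), it restricts there to a section of
$$iK_1+jK_2+(i+j-m)\Delta.$$
Now restrict to $C'\times\{q\}$. For all but finitely many $q\in C'$, we find that the class
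$$iK_{C'}+(i+j-m)q$$
is effective. Its degree is $\sigma i+j-m$, so this number is nonnegative.

Suppose that the degree is zero. Then $iK_{C'}\sim i(2h-2)q$ for infinitely many $q$. If $i>0$, this gives infinitely many points $q-q'$ of $J(C')$ killed by $i(2h-2)$. That is impossible in any characteristic. Hence $i=0$ and $j=m$, which proves (3).

As $w$ varies, the pair $(i,j)$ is always a minimal exponent of the expansion of $s$, for the product order on $\mathbb N^2$. There are only finitely many minimal exponents. By (3), each one that occurs satisfies $wi+j\ge m$ for all $w$ close enough to $\sigma$. ∎

### 3.3. The ring $R$ is not finitely generated

Suppose that $R$ has finitely many homogeneous generators $s_\alpha\in R_{a_\alpha,m_\alpha}$. By Proposition 3.2, there is a single irrational $w\in(0,\sigma)$ with $v_w(s_\alpha)\ge m_\alpha$ for every $\alpha$. Since $v_w$ is a valuation, it follows that $v_w(s)\ge m$ for all $a,m$ and all $s\in R_{a,m}$. This contradicts Proposition 3.1.

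Taking powers of the section in Proposition 3.1, the same argument applies to every Veronese subring of finite index. So $X$ is not a MDS.

### 3.4. A single divisor

Now let $k=\mathbb C$. Choose $C,E_1,E_2$ general, so that the polarised variety $J(C)\times E_1\times E_2$ has automorphism group $\{\pm1\}^3$.

We first construct $s_0\in R_{a_0,m_0}$, with $m_0>0$, such that $v_w(s_0)\le m_0$ for **all** $w$.

Near $y$, the space $Y$ is the quotient of a neighbourhood of a block diagonal period matrix by $\{\pm1\}^3$. This group acts by changing the signs of the off-diagonal blocks. Choose a normalised differential $\omega$ on $C$ with $\omega(p_2)\ne0$. Let $x$ be the corresponding entry of the block linking $C$ to $E_2$. Then $x^2$ is a holomorphic function on $Y$ near $y$.

Near $F$, the entry $x$ vanishes on $\delta_2$, because there the node cutting off the genus $h$ part persists. On the $t_2$-axis at $z$, the classical expansion of periods ([Fay, Ch. III], [Ya]) gives
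$$x=\kappa\,\omega(p_2)\,t_2+O(t_2^2),\qquad\kappa\ne0.$$

For sufficiently divisible $m_0$, it follows that $x^{m_0}$ is an analytic section of $\mathcal O(-m_0\delta_2)$ near $F$ whose expansion contains the monomial $t_2^{m_0}$. By GAGA for $\tau$, Lemma 2.1 also holds for analytic germs at $y$. Hence some $s_0\in R_{a_0,m_0}$ has an exponent $(0,j)$ with $j\le m_0$. This is the required section.

Fix a rational number $a>a_0/m_0$. Given $w\in(0,\sigma)$, take $s\in R_{a',m'}$ with $v_w(s)<m'$. For $\ell\gg0$, the element $s_0^\ell s\in R_{a'',m''}$ satisfies
$$a''<am''\qquad\text{and}\qquad v_w(s_0^\ell s)<m''.$$
Raise it to a sufficiently divisible power, and multiply by a section of a suitable multiple of $\lambda$ that does not vanish at $z$. We obtain an element of some $R_{am,m}$ with $v_w<m$.

Thus Proposition 3.1 holds inside the section ring of $a\lambda-\delta_2$. The argument of §3.3 shows that this ring is not finitely generated. The divisor is big for $a\gg0$ because $\lambda$ is big. This proves Theorem A. ∎

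## 4. Proof of Theorem B

Let $X=\overline M_3$ over $\mathbb C$. The hyperelliptic divisor has class $H=9\lambda-\delta_0-3\delta_1$. Put
$$\begin{aligned}
P&=12\lambda-\delta_0, & Q&=10\lambda-\delta_0-2\delta_1,\\
L&=28\lambda-3\delta_0-8\delta_1, & M&=21\lambda-2\delta_0-6\delta_1.
\end{aligned}$$
These classes satisfy
$$4Q=P+L,\qquad 4M=8H+12\lambda=3L+\delta_0.\tag{4}$$

Let $\Xi\subset X$ be the locus of elliptic bridges, that is, unions of two connected genus one curves meeting in two nodes. Let $G$ be the GIT quotient of the space of plane quartics. We use the following known facts.

**(a)** The class $P$ is nef [Fa]. Since $X$ has quotient singularities and $K_X=4\lambda-\delta_0$, the class $P-K_X=8\lambda$ is nef and big. So $P$ is semiample by the basepoint-free theorem.

**(b)** By [HL, Theorems 1 and 2], $Q$ is semiample, and its morphism $X\to\overline M_3(7/10)$ contracts $\Xi$ to a point. The birational map $\gamma:X\dashrightarrow G=\overline M_3(17/28)$ is regular outside $\Xi$. There it pulls an ample $\mathbb Q$-divisor back to $L$, and it contracts the hyperelliptic locus to a point.

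**(c)** GIT-stable quartics have only nodes and ordinary cusps. The complement of the stable locus $G^s\subset G$ is a curve [GIT, Ch. 4, §2].

The part of the graph of $\gamma$ lying over $\Xi$ maps into $G\setminus G^s$. Indeed, the stable reduction of a GIT-stable quartic is obtained by replacing its cusps with genus one tails. It cannot be an elliptic bridge, because complementary subcurves of such a quartic meet in at least three nodes.

### 4.1. Classes of prime divisors

Let $D=a\lambda-b_0\delta_0-b_1\delta_1$ be the class of a prime divisor other than $\delta_0,\delta_1,H$. We claim that
$$b_1\ge0,\qquad a-12b_0+b_1\ge0,\qquad3b_0-b_1\ge0,\qquad2a-7b_1\ge0.\tag{5}$$

The first two inequalities come from the standard test curves covering $\delta_1$. One moves the point of attachment along the genus two component. The other moves the tail in a pencil of cubics.

For the third, glue two points of a general genus two curve $C$. The resulting surfaces $C\times C$ cover $\delta_0$, so $D$ pulls back to an effective class, namely
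$$b_0(K_1+K_2+2\Delta)-b_1\Delta.$$
The pullback of the theta class under the sum map $C\times C\to\mathrm{Pic}^2C$ is nef. It has intersection number $8$ with each of $K_1+K_2$ and $\Delta$. Hence $24b_0-8b_1\ge0$.

For the fourth, restrict $D$ to $\overline H_3=\overline M_{0,8}/S_8$. The boundary classes $\xi_0,\xi_1,\delta_1$ form a basis of its rational Picard group and span its effective cone [KM]. By [CH],
$$\delta_0=\xi_0+2\xi_1,\qquad28\lambda=3\xi_0+8\xi_1+8\delta_1.$$
The coefficient of $\delta_1$ in the restriction of $D$ is therefore $2a/7-b_1$, and it must be nonnegative.

The inequalities (5) define the cone $\langle\lambda,P,L,M\rangle$. By (4), this cone equals
$$\langle\lambda,P,Q\rangle\ \cup\ \langle\lambda,Q,L\rangle\ \cup\ \langle\lambda,L,M\rangle.$$
The Cox ring is generated by the equations of prime divisors. So it suffices to prove finite generation for each of these three triples. The first triple consists of semiample classes.

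### 4.2. The other two cones

**Lemma 4.1.** *Let $\mu:W\to X$ be a birational morphism of normal projective varieties, and let $N_1,N_2,N_3$ be semiample $\mathbb Q$-divisors on $W$. Suppose that the contraction $\nu:W\to Z$ defined by $N_1+N_2+N_3$ is birational and contracts every $\mu$-exceptional divisor. Then $R(X;\mu_*N_1,\mu_*N_2,\mu_*N_3)$ is finitely generated.*

*Proof.* After passing to multiples, the $N_i$ descend to semiample line bundles on the normal variety $Z$. A section of $\sum m_i\mu_*N_i$ is a rational section of $\sum m_iN_i$ with poles only along $\mu$-exceptional divisors. It is therefore regular in codimension one on $Z$, and hence regular. So the ring equals $R(W;N_1,N_2,N_3)$, which is finitely generated. ∎

In both applications below, $\nu$ is birational because $\lambda$ is big. Exceptional divisors have dimension $5$. We omit pullbacks from the notation.

**The triple $(\lambda,Q,L)$.** Let $W_1$ be the normalised graph of $\gamma$. Let $L'$ be the semiample divisor on $W_1$, pulled back from $G$, that pushes forward to $L$.

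Every exceptional divisor lies over $\Xi$. Its images under the morphisms defined by $\lambda$, $Q$ and $L'$ have dimensions at most $2$, $0$ and $1$, respectively. So it is contracted by $\lambda+Q+L'$, and Lemma 4.1 applies.

**The triple $(\lambda,L,M)$.** On $W_1$ we have $L=L'+E$, where $E$ lies over $\Xi$ and is effective by the negativity lemma. By (4),
$$8H+12\lambda\sim_{\mathbb Q}(\delta_0+3E)+3L'.$$
For sufficiently divisible $\ell$, let $W_2\to W_1$ be the normalised blow-up of the ideal
$$\mathcal O(-8\ell H)+\mathcal O(-\ell(\delta_0+3E)).$$
Write its inverse image ideal as $\mathcal O(-\ell T)$. Then $T$ is exceptional over $X$, and the divisors
$$D_1=8H-T,\qquad D_2=\delta_0+3E-T$$
are effective and disjoint. Define $M'$ by
$$4M'=D_1+12\lambda\sim_{\mathbb Q}D_2+3L'.$$
It pushes forward to $M$.

Consider the sections of $4\ell M'$ of two kinds: the equation of $\ell D_1$ times a section pulled back from the Satake compactification $Y$, and the equation of $\ell D_2$ times a section pulled back from $G$. They have no common zero, so $M'$ is semiample. On each fibre of $W_2\to Y\times G$ they span a space of dimension at most two, so they map that fibre into a line.

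An exceptional divisor of $W_2\to X$ lies either over $\Xi$ or, generically, over $(H\cap\delta_0)\setminus\Xi$. Its image in $Y\times G$ has dimension at most $2+1$ in the first case and at most $3+0$ in the second. Its image under the morphism defined by $\lambda+L'+M'$ therefore has dimension at most $4$. Lemma 4.1 applies, and Theorem B follows. ∎

## 5. Proof of Theorem C

We return to the notation of §2.

**Lemma 5.1.** *Let $V$ be a projective variety. Suppose there are morphisms $\iota:V\to X_U$, with image in the fibre over $y$, and $\rho:X_U\to V$, such that $\rho\circ\iota=\mathrm{id}$. Let $L_j$ and $G_j$ be line bundles on $X$ and $V$ with $L_j|_{X_U}\cong\rho^*G_j$. If $R(X;A,L_1,\dots,L_p)$ is finitely generated, then so is $R(V;G_1,\dots,G_p)$.*

*Proof.* By Lemma 2.1, the ring $R(X_U;\rho^*G_1,\dots,\rho^*G_p)$ is a finitely generated $\mathcal O(U)$-algebra. The homomorphism $\iota^*$ from this ring to $R(V;G_1,\dots,G_p)$ is surjective, because $\rho^*$ splits it. It sends $\mathcal O(U)$ to the constants. ∎

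We take $V=\overline M_{0,m}$. Its Picard group is generated by the boundary divisors $\delta_I$, for $I\subset\{1,\dots,m\}$ with $2\le|I|\le m-2$.

In each case we construct $\iota$ and $\rho$, and show that every $\rho^*\delta_I$ is the restriction of a divisor coming from the moduli space under consideration. If that space were a MDS, then Lemma 5.1, applied to multiples of the classes $\pm\delta_I$, would make the Cox ring of $\overline M_{0,m}$ finitely generated. This would contradict the hypothesis.

### 5.1. The symmetric quotient

Suppose that $\overline M_{0,n}/S_n$ is a MDS, and put $X=\overline M_{0,n}$. Every ring $R(X;L_1,\dots,L_p)$ of line bundles pulled back from the quotient is then finitely generated. Indeed, it is a domain whose ring of $S_n$-invariants is finitely generated, so it is finite over that ring by finiteness of integral closure.

For $n\ge2^m+3$, partition the markings into blocks $A_1,\dots,A_m$ of sizes
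$$3,\ \ 2,\ 4,\ \dots,\ 2^{m-2},\ \ n-2^{m-1}-1.$$
These numbers are at least $2$ and have pairwise distinct subset sums. Write $A_I=\bigcup_{i\in I}A_i$.

Fix smooth rational curves $T_i$ marked by $A_i\cup\{*\}$. Let $\iota:\overline M_{0,m}\to X$ attach $T_i$ at the $i$-th marking. Let $\rho:X\to\overline M_{0,m}$ forget all but one marking in each block. Then $\rho\circ\iota=\mathrm{id}$.

Let $f:X\to(\mathbb P^{n-3})^n$ be the product of the Kapranov morphisms [Ka]. It is defined by the symmetric class $\sum\psi_j$. The $j$-th Kapranov morphism records exactly the component containing the marking $j$, together with the images of all the markings under retraction onto that component.

Hence $f\circ\iota$ is constant. Conversely, any curve with the same image under $f$ has every $T_i$ as a tail. So $F=\iota(\overline M_{0,m})$ is a full set-theoretic fibre of $f$.

The only boundary divisors meeting $F$ are the $\delta_{A_I}$. Shrink $U$ to remove the others. Then $\rho^*\delta_I=\delta_{A_I}$ on $X_U$.

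Now consider the sum of all boundary divisors of $X$ with $|A_I|$ markings on one side. It is symmetric, so a multiple of it descends to the quotient. Because the subset sums are distinct, its restriction to $X_U$ is $\delta_{A_I}$. This proves part 1.

### 5.2. Kontsevich spaces

Let $X=\overline M_{0,0}(\mathbb P^r,d)$ with $r\ge3$ and $d\ge2^m-1$. Let $f$ be the morphism to the Chow variety that sends a stable map to its image cycle. Write $d=d_1+\dots+d_m$, where the $d_i$ are
$$1,\ 2,\ 4,\ \dots,\ 2^{m-2},\ \ d-2^{m-1}+1.$$
The subset sums $d_I=\sum_{i\in I}d_i$ are pairwise distinct.

Choose smooth rational curves $T_i\subset\mathbb P^r$ of degrees $d_i$ that pass through a point $x$ and are otherwise disjoint. This is possible for $r\ge3$, by taking general translates under the stabiliser of $x$. Let $\iota:\overline M_{0,m}\to X$ attach the $T_i$, at $x$, to a contracted $m$-pointed curve.

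The image $F$ of $\iota$ is a full set-theoretic fibre of $f$. To see this, take a stable map with cycle $\sum T_i$. It has exactly one component over each $T_i$, mapping isomorphically, and all its other components are contracted. By stability, each maximal connected contracted subcurve meets at least three of the $T_i$, so it maps to $x$. A node joining two of the $T_i$ also maps to $x$. Thus each $T_i$ is a tail attached at $x$.

The maps in $F$ have no nontrivial automorphisms. So near $F$ the space $X$ is smooth and carries a universal curve [FP].

Choose a hyperplane that misses $x$ and is transverse to every $T_i$. Over a small enough $X_U$, its preimage in the universal curve is a finite étale cover of degree $d$ that avoids the nodes. This cover is trivial over $F$. By Lemma 2.2, we can choose $U$ so that it is a disjoint union of $d$ sections.

For each $i$, keep one section that meets $T_i$. Forgetting the map and stabilising defines a morphism $\rho:X_U\to\overline M_{0,m}$ with $\rho\circ\iota=\mathrm{id}$.

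Since the subset sums are distinct, a node of a curve in $F$ splits the degree as $(d_I,d-d_I)$ exactly when it separates the tails indexed by $I$ from the other tails. There is at most one such node. For $2\le|I|\le m-2$, it survives stabilisation, and its smoothing parameter cuts out both $\rho^*\delta_I$ and the boundary divisor $\Delta_{d_I,d-d_I}$ of $X$. These two divisors therefore agree on $X_U$, after shrinking $U$. This proves part 2. ∎
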